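\documentclass[11pt]{article}
\usepackage{a4,amsmath,amssymb,amsthm,hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\renewcommand{\labelenumi}{(\alph{enumi})}

\newcommand{\Qp}{{\mathbb Q_p}}
\newcommand{\Cp}{{\mathbb C_p}}
\newcommand{\Kb}{{\overline K}}
\newcommand{\dR}{{\rm dR}}
\newcommand{\cris}{{\rm cris}}
\newcommand{\st}{{\rm st}}
\newcommand{\BB}{\mathbb B}
\newcommand{\BT}{\mathbb T}
\newcommand{\BZ}{\mathbb Z}
\newcommand{\CE}{\mathcal E}
\newcommand{\CF}{\mathcal F}
\newcommand{\CH}{\mathcal H}
\newcommand{\CL}{\mathcal L}
\newcommand{\CN}{\mathcal N}
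\newcommand{\CO}{\mathcal O}
\newcommand{\CU}{\mathcal U}
\newcommand{\CV}{\mathcal V}
\newcommand{\CW}{\mathcal W}
\newcommand{\CX}{\mathcal X}
\newcommand{\hO}{\widehat{\mathcal O}}
\newcommand{\Fg}{\mathfrak g}
\newcommand{\uD}{\underline D}
\newcommand{\wt}{\widetilde}
\newcommand{\CHom}{\mathcal Hom}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Grass}{Grass}
\DeclareMathOperator{\Spa}{Spa}
\DeclareMathOperator{\Rep}{Rep}
\DeclareMathOperator{\gr}{gr}

\begin{document}

\title{The Conjecture of Rapoport and Zink\\ for Arbitrary Hodge--Tate Weights}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent
Rapoport and Zink conjectured that the crystalline Galois representations attached to the classical points of a $p$-adic period space are the fibers of a local system. Hartl constructed this local system for two consecutive Hodge--Tate weights, and it is now known to exist for all minuscule cocharacters. We show that for every other cocharacter the conjecture fails, and that it fails on every non-empty open subspace.

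More generally we determine, for arbitrary weights, the analytic families of filtered isocrystals whose Galois representations are the fibers of a local system. They are exactly the families which satisfy Griffiths transversality and are admissible at every analytic point. Both results follow from a rigidity theorem. If a local system on a smooth connected space has the prescribed fibers at a somewhere dense set of classical points, then the family is transversal and admissible everywhere, and the local system is a potentially unramified twist of the canonical one.
\end{abstract}

\tableofcontents

\section{Introduction}

Let $G$ be a connected reductive group over $\Qp$, let $b\in G(K_0)$ with $K_0=W(\overline{\mathbb F}_p)[\frac1p]$, and let $\{\mu\}$ be a conjugacy class of cocharacters of $G$. A point of the associated flag variety $\CF$ puts a filtration on the isocrystal $(V\otimes K_0,b\varphi)$ for every representation $V$ of $G$. At the classical points of the period space $\CF^{wa}\subset\CF$ these filtered isocrystals are weakly admissible, so by Colmez and Fontaine \cite{CF} they come from crystalline Galois representations. Rapoport and Zink \cite[p.~29]{RZ} conjectured that these representations are the fibers of a local system on a space which is \'etale over $\CF^{wa}$ and has the same classical points.

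For two consecutive Hodge--Tate weights, Hartl \cite[Theorems 6.6, 6.8, 8.4]{Ha} constructed such a space and the local system on it, using work of Faltings \cite{Fa}. The work of Kedlaya--Liu, Caraiani--Scholze and Scholze--Weinstein \cite{KL,CS,SW} extends this to all minuscule $\mu$. The resulting \emph{admissible locus} $\CF^a$ was compared with $\CF^{wa}$ by Chen, Fargues and Shen \cite{CFS}, and it is connected by Gleason and Louren\c co \cite{GL}. For general $\mu$ the same construction gives a local system on an open part of a $B_\dR^+$-Grassmannian. It can be pulled back to the admissible part of any smooth family which satisfies Griffiths transversality; see Howe and Klevdal \cite[Theorem 5.4]{HK}.

This article is about the converse. Scholze \cite[\S1]{Sch} pointed out that the conjecture should be wrong for non-minuscule $\mu$, because the universal filtration is then not transversal for the constant connection; see also \cite[Remark 2.4(a)]{Ha}. This excludes a local system whose de Rham realization is the universal filtered isocrystal. The conjecture, however, prescribes only the isomorphism classes of the individual fibers. These determine each filtration only up to the automorphism group of the isocrystal, whose orbits may be Zariski dense, and they prescribe no connection.

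Our main result, Theorem~\ref{ThmMain}, starts from even less. Take any family of filtered isocrystals on a smooth connected space $X$ and any local system $\CV$ on $X$. Assume that they match at a set of classical points which is dense in some open set, however small. Then the family is transversal, it is admissible at \emph{every} analytic point of $X$, and $\CV$ is a twist of the local system given by the known construction. We deduce a necessary and sufficient condition for the existence of the local system on an arbitrary reduced space over $\CF$ (Theorem~\ref{ThmCrit}). We also deduce that the conjecture, in its original form and in the refined form \cite[Conjecture 2.3]{Ha}, holds if and only if $\mu$ is minuscule (Theorem~\ref{ThmRZ}). Corollary~\ref{CorDim} gives the exact maximal dimension of a subspace of $\CF$ which carries the local system.

The proof has a local and a global part. Near a classical point, theorems of Liu--Zhu \cite{LZ} and Shimizu \cite{Shi} attach to $\CV$ a second family of filtered isocrystals, which is transversal. Using that $K_0$ has infinite degree over $\Qp$, we show in Section~\ref{SectLocal} that an isomorphism of the two families at one well chosen point is an isomorphism on a whole neighborhood. This already disproves the conjecture for non-minuscule $\mu$.

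The global part is harder, because morphisms of local systems have no analytic continuation in general. For example, the Tate module of the universal elliptic curve has a trivial quotient on an ordinary residue disc, but no potentially unramified quotient at a supersingular point. In Section~\ref{SectFlat} we prove that continuation is possible when the Hodge filtration is stable under the connection. This uses the monodromy theorem of Morita and Ohkubo \cite{Mo,Oh} at Shilov points, an idea we take from Shimizu \cite{Shi} and Guo--Yang \cite{GY}. In Section~\ref{SectCont} we reduce to that case by freezing the filtration at an auxiliary classical point, which is supplied by Section~\ref{SectBundles}. We do not need the recent relative monodromy theorems of \cite{DMY,Du}. Section~\ref{SectdR} recalls the results we quote, and Appendix~\ref{App} contains three elementary lemmas.

\section{The Conjecture of Rapoport and Zink in Families}\label{SectConj}

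Fix an algebraic closure $\Kb$ of $K_0$ with completion $\Cp$, and let $K\subset\Kb$ be finite over $K_0$. Rigid spaces are quasi-separated and are viewed as adic spaces, so a \emph{point} need not be classical. For $K\subset L\subset\Kb$ we give $X(L)$ its $p$-adic topology. A \emph{local system} is an \'etale local system of finite dimensional $\Qp$-vector spaces. It has a $\BZ_p$-lattice near every point \cite[\S8.4]{KL}. Two Galois representations are \emph{potentially isomorphic} if they are isomorphic on an open subgroup.

\begin{definition}
A \emph{family of filtered isocrystals} $\uD=(D,\varphi,F^\bullet)$ on a rigid space $X$ over $K$ is an isocrystal $(D,\varphi)$ over $K_0$ with a finite decreasing filtration of $D\otimes_{K_0}\CO_X$ by subbundles. We let $\End(\uD)$ be the finite dimensional $\Qp$-algebra of endomorphisms of $(D,\varphi)$ which preserve all $F^i$. If $X$ is smooth, $\uD$ is \emph{transversal} if $(1\otimes d)F^i\subset F^{i-1}\otimes\Omega^1_X$ for all $i$.

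For a local system $\CV$ on $X$ let $\Sigma(\CV,\uD)$ be the set of $x\in X(\Kb)$ such that $\uD_x$ is weakly admissible and $\CV_x$ is potentially isomorphic to $V_\cris(\uD_x)$.
\end{definition}

A transversal family defines a vector bundle on the Fargues--Fontaine curve at each geometric point of $X$; see Section~\ref{SectBundles}. We call $\uD$ \emph{admissible} if all these bundles are trivial. Their global sections then form a local system $\CV(\uD)$ whose classical fibers are the $V_\cris(\uD_x)$.

\begin{theorem}\label{ThmMain}
Let $X$ be smooth and geometrically connected over $K$. Let $\uD$ be a family of filtered isocrystals and $\CV$ a local system on $X$. Assume that for some field $K\subset L\subset\Kb$ the set $\Sigma(\CV,\uD)\cap X(L)$ is dense in a non-empty open subset of $X(L)$. Then:
\begin{enumerate}
\item $\uD$ is transversal.
\item $\uD$ is admissible.
\item There is a local subsystem $\CU\subset\CHom(\CV,\CV(\uD))$ of free $\End(\uD)$-modules of rank one, whose local generators are isomorphisms, and which has finite monodromy at every classical point. In particular $\Sigma(\CV,\uD)=X(\Kb)$.
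\end{enumerate}
\end{theorem}

Thus $\CV$ is the twist of $\CV(\uD)$ by an $\End(\uD)^\times$-torsor with finite monodromy at all classical points. Conversely every such twist satisfies the hypothesis, so the theorem classifies these local systems.

Now let $(G,b,\{\mu\})$ be as in the introduction. Let $\breve E/K_0$ be the field of definition of $\{\mu\}$, let $\CF$ be the flag variety over $\breve E$, and put $J(\Qp)=\{g\in G(K_0):gb=b\varphi(g)\}$. We assume $\CF^{wa}\neq\emptyset$. A morphism $f:X\to\CF$ and a representation $V\in\Rep_\Qp G$ give a family $\uD_f(V)$ with isocrystal $(V\otimes K_0,b\varphi)$. We call $f$ \emph{interpolable} if it maps all classical points to $\CF^{wa}$ and there is a tensor functor from $\Rep_\Qp G$ to local systems on $X$ whose fiber at every classical point $x$ is isomorphic to the tensor functor $V\mapsto V_\cris(\uD_f(V)_x)$.

The original conjecture asks for an interpolable \'etale morphism to $\CF^{wa}$ which is bijective on classical points. Hartl's refinement reads as follows.

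\begin{conjecture}[{\cite[Conjecture 2.3]{Ha}}]\label{ConjRZ}
Consider the open subspaces of the Berkovich space $\CF^{wa}$ which are dense, arcwise connected and $J(\Qp)$-stable, contain all classical points, and have an interpolable inclusion into $\CF$. Among them there is a largest one.
\end{conjecture}

In the next two theorems $V$ is a fixed faithful representation of $G$.

\begin{theorem}\label{ThmCrit}
Let $X$ be a reduced rigid space with a resolution of singularities $\pi:X'\to X$, and let $f:X\to\CF$ be a morphism. The following are equivalent.
\begin{enumerate}
\item $f$ is interpolable.
\item There is a local system $\CV$ on $X$ with $\Sigma(\CV,\uD_f(V))=X(\Kb)$.
\item The family $\uD_{f\pi}(V)$ on $X'$ is transversal and admissible.
\end{enumerate}
\end{theorem}

Recall that $\mu$ is \emph{minuscule} if its weights on $\Fg={\rm Lie}\,G$ lie in $\{-1,0,1\}$. In that case the universal family on $\CF$ is transversal, and $\CF^a$ is the largest open subspace on which it is admissible. For two consecutive weights $\CF^a$ is the space $\breve\CF^0_b$ of \cite{Ha}.

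\begin{theorem}\label{ThmRZ}
\begin{enumerate}
\item If $\mu$ is not minuscule, both forms of the conjecture are false. More precisely, let $f:X\to\CF_K$ be \'etale and let $\CV$ be any local system on $X$. Then $\Sigma(\CV,\uD_f(V))\cap X(L)$ is nowhere dense in $X(L)$ for every field $K\subset L\subset\Kb$.
\item If $\mu$ is minuscule, Conjecture~\ref{ConjRZ} holds and the largest subspace is $\CF^a$. Moreover, let $f:X\to\CF_K$ be a morphism with $X$ smooth and geometrically connected. If the restriction of $\CV(\uD_f(V))$ to some non-empty open subset of $f^{-1}(\CF^a_K)$ extends to a local system on $X$, then $f(X)\subset\CF_K^a$.
\end{enumerate}
\end{theorem}

\begin{remark}
(a) Density in Theorem~\ref{ThmMain} cannot be weakened to Zariski density. Let $b$ be basic and $x\in\CF^{wa}(K)$. The constant local system on $\CF_K$ with fiber $V_\cris(\uD_x)$ matches the universal family along the Zariski dense orbit $J(\Qp)x$, whatever $\mu$ is.

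\smallskip\noindent
(b) The twist in Theorem~\ref{ThmMain}(c) cannot be omitted. An \'etale double cover of a formal model of $X$ splits at all classical points, so twisting by its sign character changes no classical fiber. The theorem thus describes the ambiguity discussed in \cite[Remark 2.4(d)]{Ha}.

\smallskip\noindent
(c) Admissibility in Theorem~\ref{ThmCrit}(c) does not follow from transversality and weak admissibility, by \cite[Example 6.7]{Ha}.
\end{remark}

\section{De Rham Local Systems}\label{SectdR}

For a perfectoid space $S$ over $K$ let $\CX_S$ be the Fargues--Fontaine curve of its tilt. It contains $S$ as a divisor $\infty$, and the completion of its structure sheaf along $\infty$ is $\BB_\dR^+$. Let $\xi$ be a local generator of the kernel of $\theta:\BB^+_\dR\to\hO$. Over $\Cp$ we use Fontaine's element $\xi=t$. We abbreviate $B_\dR=\BB_\dR(\Cp)$.

An \emph{FF-bundle} $\CE$ over a rigid space $X$ is a compatible system of vector bundles on $\CX_S$ for all perfectoid $S\to X$. Let $\widehat\CE$ be its completion along $\infty$. A $\BB_\dR^+$-lattice $\Lambda\subset\widehat\CE[\xi^{-1}]$ defines an FF-bundle $\CE[\Lambda]$ which agrees with $\CE$ away from $\infty$ and has completion $\Lambda$. A morphism $\CE_1[\Lambda_1]\to\CE_2[\Lambda_2]$ is the same as a morphism from $\CE_1$ to $\CE_2$, with a pole allowed along $\infty$, whose completion maps $\Lambda_1$ into $\Lambda_2$. We identify morphisms with their completions.

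We say that $\CE$ is \emph{trivial at} a point if it is trivial over a completed algebraic closure of the residue field. By \cite{FF} this means semistable of degree zero. It depends only on the underlying rank one point.

\begin{theorem}[Kedlaya--Liu \cite{KL}; see {\cite[II.2.19, II.2.20]{FS}}]\label{ThmKL}
The set of points at which an FF-bundle is trivial is open. The functor $\CW\mapsto\CW\otimes\CO_\CX$ is an equivalence from local systems to FF-bundles which are trivial at all points.
\end{theorem}

Let $X$ be smooth over $K$. A \emph{flat bundle} on $X$ is a vector bundle $M$ with an integrable connection $\nabla$. A subsheaf or a filtration is \emph{flat} if it is $\nabla$-stable. Flat coherent subsheaves are subbundles. We recall a construction from \cite[\S7]{Sch}. Locally a morphism $S\to X$ from a perfectoid space lifts to a continuous $K$-homomorphism $\iota:\CO_X\to\BB_\dR^+(S)$. For a filtration $F$ of $M$ by subbundles with $\nabla F^i\subset F^{i-1}\otimes\Omega^1_X$ put
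\[
M^+=\iota^*M,\qquad \Lambda(F)=\sum_i\xi^{-i}\iota^*F^i\;\subset\;M^+[\xi^{-1}].
\]
By Taylor's formula both are independent of $\iota$. They commute with pullback and with tensor operations. The sheaf $\Lambda(F)/\xi\Lambda(F)$ has a finite filtration with graded pieces $\gr_F^iM\otimes\hO(-i)$. For $x\in X(\Kb)$ we write $M_x$ for the fiber over $\Kb$, so that $M_x\subset M^+_x=M_x\otimes_\Kb B_\dR^+$.

A local system $\CW$ is \emph{de Rham} if $\CW\otimes\BB^+_\dR\cong\Lambda(F)$ for some such $(M,\nabla,F)$. This triple $D_\dR(\CW)$ is functorial in $\CW$, and at classical points it is Fontaine's \cite[Theorem 7.6, Definition 8.3]{Sch}. We regard $\CW$ as a subsheaf of $M^+[\xi^{-1}]$.

We say that $\CW$ has \emph{weight zero} if $\gr^i_FM=0$ for $i\ne0$. Then $\CW\subset M^+$. As the residue field of $K$ is algebraically closed, Sen's theorem \cite{Sen} shows that such a $\CW$ has finite monodromy at every classical point $x$. Hence $\CW_x\otimes\Kb=M_x$.

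\begin{theorem}[Liu--Zhu {\cite[Theorem 3.9]{LZ}}; see \cite{DLLZ} for our base field]\label{ThmLZ}
A local system on a smooth connected rigid space is de Rham if its fiber at one classical point is de Rham.
\end{theorem}

For a connected affinoid $X$ let $\wt X$ be its universal profinite \'etale cover. It is a connected affinoid perfectoid space over $\Cp$, and $\hO(\wt X)$ is the completion, for the supremum norm, of the ring of functions on the finite covers \cite[proof of Theorem 4.9]{Sch}. A \emph{torus} is a space $\BT=\Spa K\langle T_1^{\pm1},\dots,T_d^{\pm1}\rangle$, or its analog over a finite extension of $K$.

\begin{theorem}[Shimizu {\cite[Theorem 1.9]{Shi}}]\label{ThmShi}
Let $\CW$ be a de Rham local system with a $\BZ_p$-lattice on $\BT$. Assume that $M=D_\dR(\CW)$ is spanned by its space $M^\nabla$ of horizontal sections. Then $\CW$ is horizontal semistable over a finite extension $K'$ of $K$.
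\end{theorem}

With $W=\CW(\wt\BT)$ this means the following. There is a $(\varphi,N)$-module $D'$ over $K_0$ with $D'\otimes_{K_0}K'=M^\nabla\otimes_KK'$, such that the de Rham comparison comes from an isomorphism $W\otimes\BB_\st(\wt\BT)\cong D'\otimes\BB_\st(\wt\BT)$ compatible with $\varphi$, $N$ and $\pi_1(\BT_{K'})$.

\begin{corollary}\label{CorShi}
\begin{enumerate}
\item For $x\in\BT(\Kb)$ the representation $\CW_x$ is semistable over $K'(x)$, with filtered $(\varphi,N)$-module $(D',F_x)$.
\item If $F$ is flat, then $W\subset M^\nabla\otimes_KB_\dR$ inside $M^\nabla\otimes_K\BB_\dR(\wt\BT)$.
\end{enumerate}
\end{corollary}

\begin{proof}
(a) Evaluate the comparison at a $\Cp$-point of $\wt\BT$ above $x$.

(b) Here $F$ comes from a filtration of $M^\nabla$. The space $W={\rm Fil}^0(D'\otimes\BB_\st(\wt\BT))^{\varphi=1,N=0}$ contains the analogous space formed with $\BB_\st(\Cp)$. By (a) the latter already has dimension $\dim W$.
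\end{proof}

The spreading out in the next proof is the one used in \cite{GY}.

\begin{lemma}\label{LemShilov}
Let $\CW$ be a de Rham local system on a smooth connected affinoid $X$, and let $\eta$ be a Shilov point of $X$. There are an open polydisc $\Delta$ over a finite extension of $K$ and a morphism $\Delta\to X$ with the following properties. The pullback of $M=D_\dR(\CW)$ to $\Delta$ is spanned by horizontal sections, and $\eta$ lies in the closure of the image of $\Delta$ in the Berkovich space of $X$.
\end{lemma}

\begin{proof}
The completed residue field $\CH(\eta)$ is discretely valued, and $\CW_\eta$ is a de Rham representation of its Galois group with module $M\otimes\CH(\eta)$. The theorem of Morita \cite{Mo} and Ohkubo \cite[Main Theorem]{Oh} says that a de Rham representation of a complete discretely valued field, with possibly imperfect residue field, becomes semistable over a finite extension.

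This extension is $\CH(\eta')$ for a point $\eta'$ of a finite \'etale cover of an affinoid neighborhood of $\eta$ \cite[Theorem 3.4.1]{Be}, and $\eta'$ is a Shilov point of that cover. By the reduced fiber theorem \cite{BLR}, after a finite extension $K'/K$ the cover has an affine formal model with reduced, hence generically smooth, special fiber. Shrinking it, we obtain a smooth connected affine formal $\CO_{K'}$-scheme, \'etale over the formal torus with coordinates $T_1,\dots,T_d$, whose generic fiber $Y$ is \'etale over $X$. Its unique Shilov point, again called $\eta'$, lies above $\eta$, the representation $\CW_{\eta'}$ is semistable, and we may assume $M$ free on $Y$.

Now $\CH(\eta')=L_0\otimes_{K_0}K'$, where $L_0$ is unramified over the completion of $K_0(T_1,\dots,T_d)$ for the Gauss norm. By semistability the connection on $M\otimes\CH(\eta')$ comes from $D_\st(\CW_{\eta'})$, which is a connection over $L_0$ with a Frobenius structure. By Dwork's argument such a connection has generic radius of convergence $1$; see \cite[Theorem 17.2.1]{Ke}. That is, the matrices $C_n$, $n\in\mathbb N^d$, of the operators $\nabla^n/n!$ on a basis of $M$ satisfy $|C_n|_{\eta'}\rho^{|n|}\to0$ for all $\rho<1$.

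Since $|\cdot|_{\eta'}$ is the supremum norm of $Y$, the Taylor solutions converge on the residue polydisc $\Delta$ of any closed point of the special fiber. The Gauss points of radius $\rho$ in $\Delta$ tend to $\eta'$ as $\rho\to1$.
\end{proof}

\section{Constructing Vector Bundles from Filtrations}\label{SectBundles}

We write $\CE[F]$ for $\CE[\Lambda(F)]$. An isocrystal $D$ defines an FF-bundle $\CE(D)$ with completion $D\otimes_{K_0}\BB^+_\dR$. Over $\Cp$ its sections away from $\infty$ are $(D\otimes B_\cris)^{\varphi=1}$. For a transversal family we put
\[
\CE(\uD):=\CE(D)[F].
\]
Its degree at every point is $t_H-t_N$. At a classical point $x$ it is trivial if and only if $\uD_x$ is weakly admissible, and then its space of global sections is $V_\cris(\uD_x)$ \cite[Chapter 10]{FF}. If it is trivial at all points, Theorem~\ref{ThmKL} gives the local system $\CV(\uD)\subset D\otimes\BB_\dR$ with $\CE(\uD)=\CV(\uD)\otimes\CO_\CX$.

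Likewise a de Rham local system $\CV$ with $D_\dR(\CV)=(M,\nabla,F')$ defines
\[
\CE(\CV):=(\CV\otimes\CO_\CX)[M^+],\qquad\text{so that}\qquad\CE(\CV)[F']=\CV\otimes\CO_\CX.
\]

The proof of the next proposition uses the Galois invariance of the Harder--Narasimhan filtration, as does the proof of ``weakly admissible implies admissible'' in \cite{FF}.

\begin{proposition}\label{PropClassical}
Let $\uD$ be a transversal family on a smooth geometrically connected space $X$. Let $C\supset\Cp$ be a complete algebraically closed field with countable value group. Let $\CE$ be any vector bundle on $\CX_C$ with an isomorphism $\widehat\CE\cong D\otimes_{K_0}\BB_\dR^+(C)$, and form the FF-bundle $\CE[F]$ over $X_C$. If it is trivial at some $y\in X(C)$, then it is trivial at some $w\in X(\Kb)$.
\end{proposition}

\begin{proof}
After enlarging $K$, the space $X$ has an open subspace isomorphic to the closed unit polydisc. Since $|C^\times|$ is countable, this polydisc has over $C$ a point $\zeta$ as in Lemma~\ref{LemMonomial}. By part (a) of that lemma and Theorem~\ref{ThmKL} it suffices to show that $\CE[F]$ is trivial at $\zeta$. Its degree there is zero, because it is zero at $y$.

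Suppose it is not semistable. Let $C'$ be a completed algebraic closure of $\CH(\zeta)$. Let $r$ be the rank and $\CL$ the determinant of the first step of the Harder--Narasimhan filtration on $\CX_{C'}$. Then $\deg\CL>0$, and the line $\widehat\CL[t^{-1}]\subset\wedge^rD\otimes\BB_\dR(C')$ is stable under the Galois group of $\CH(\zeta)$. A generator of this line with one coordinate equal to $1$ is Galois invariant. By Lemma~\ref{LemMonomial}(b), and after multiplying by a power of $t$, we find
\[
\widehat\CL=\BB^+_\dR(C')\,v\qquad\text{with}\quad v\in\wedge^rD\otimes\BB_\dR(C).
\]

Put $\Lambda=\wedge^r\Lambda(F)$. The constant section $v$ lies in $\Lambda$ at $\zeta$, and we claim that it lies in $\Lambda$ on all of $X_C$. Let $m\ge0$ be minimal with $t^mv\in\Gamma(X_C,\Lambda)$. If $m>0$, the image of $t^mv$ in $\Lambda/t\Lambda$ is non-zero and vanishes at $\zeta$. Now $\Lambda/t\Lambda$ is an iterated extension of sheaves $E\otimes\hO$ with $E$ a vector bundle on $X_C$. The sections of $E\otimes\hO$ over $X_C$ are the analytic sections of $E$ \cite[Proposition 3.23]{Sch2}. An analytic section which vanishes at $\zeta$ vanishes on the polydisc, hence on the connected space $X_C$. This contradiction proves the claim.

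In particular $v$ lies in $\Lambda$ at $y$. So $\CL$ has a non-zero map to the base change of $\wedge^r\CE[F]_y$ to $\CX_{C'}$. This bundle is trivial and $\deg\CL>0$, which is impossible.
\end{proof}

\section{The Local Case}\label{SectLocal}

\begin{proposition}\label{PropLocal}
Under the hypothesis of Theorem~\ref{ThmMain} the local system $\CV$ is de Rham, say with $D_\dR(\CV)=(M,\nabla,F')$. After a finite extension of $K$ there are an open torus $\BT\subset X$, a point $x_0\in\BT(K)\cap\Sigma(\CV,\uD)$, and a horizontal isomorphism
\[
j:M|_\BT\xrightarrow{\ \sim\ }D\otimes_{K_0}\CO_\BT\qquad\text{with}\quad j(F')=F,
\]
whose fiber at $x_0$ is induced by an isomorphism of Galois representations $\CV_{x_0}\cong V_\cris(\uD_{x_0})$. Moreover, $\uD$ is transversal on $X$.
\end{proposition}

\begin{proof}
Write $\Sigma=\Sigma(\CV,\uD)$, and let $O\subset X(L)$ be a non-empty open set in which $\Sigma\cap O$ is dense. Enlarging $K$ inside $L$, we may assume that $\Sigma\cap O$ contains a $K$-rational point. The fiber of $\CV$ there is potentially crystalline, so $\CV$ is de Rham by Theorem~\ref{ThmLZ}.

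Take a polydisc around this point so small that its $L$-points lie in $O$, that $\CV$ has a lattice on it, and that the formal horizontal sections of $M$ converge on it. Choose an open torus $\BT$ over $K$ in this polydisc, and let $K'$ and $D'$ be given by Theorem~\ref{ThmShi}.

All finite extensions of $K$ have the same residue field. So by Corollary~\ref{CorShi}(a), for each $x\in\Sigma\cap\BT(L)$ a potential isomorphism $\CV_x\cong V_\cris(\uD_x)$ induces an isomorphism of isocrystals $j_x:D'\to D$ with $j_x(F'_x)=F_x$.

For $j$ in the finite dimensional $\Qp$-vector space $\Hom_\varphi(D',D)$ let $\Phi(j)$ be the collection of the maps $F'^i\to(D\otimes\CO)/F^i$ induced by $j$. It is a section of a vector bundle on $\BT_{K'}$, which we embed as a direct summand in a free one. The map $\Phi$ is $\Qp$-linear. By Lemma~\ref{LemEval} and the density of $\Sigma$ in $\BT(L)$, there is an $x_0\in\Sigma\cap\BT(L)$ such that evaluation at $x_0$ is injective on the image of $\Phi$. As $\Phi(j_{x_0})$ vanishes at $x_0$, it vanishes identically. So $j=j_{x_0}\otimes1$ maps each $F'^i$ into $F^i$, and onto $F^i$ because the ranks agree.

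Since $F'$ is transversal and $j$ is horizontal, the $\CO_X$-linear maps $F^i\to((D\otimes\CO_X)/F^{i-1})\otimes\Omega^1_X$ induced by $1\otimes d$ vanish on $\BT$. Hence they vanish on $X$.
\end{proof}

\section{The Case of a Flat Filtration}\label{SectFlat}

In this section $X$ is smooth and connected, and $\CW$ is a de Rham local system on $X$ such that the filtration $F$ of $M=D_\dR(\CW)$ is flat. We fix a flat subbundle $H\subset F^0$.

\begin{proposition}\label{PropFlat}
There is a de Rham local subsystem $\CU\subset\CW$ of weight zero, contained in $H^+$, such that $\CU_x=\CW_x\cap H_x$ for all $x\in X(\Kb)$. The intersection is taken in $M_x\otimes_\Kb B_\dR$.
\end{proposition}

We first work modulo $\xi$. Let $\CN$ be the image of $H^+\subset\Lambda(F)=\CW\otimes\BB^+_\dR$ in $\CW\otimes\hO$. A local splitting of $F$ shows that $\CN$ is a subbundle, isomorphic to $(H/H\cap F^1)\otimes\hO$.

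\begin{lemma}\label{LemFlat}
There is a local subsystem of $\CW$ with fiber $\CW_x\cap\CN_x$ at every $x\in X(\Kb)$.
\end{lemma}

\begin{proof}
A local subsystem is determined by its classical fibers, so the assertion is \'etale local on $X$. Assume that $X$ is a connected affinoid on which $\CW$ has a lattice. Let $\Pi$ be the Galois group of $\wt X\to X$ and put $W=\CW(\wt X)$. Then $\CN$ defines a morphism
\[
h:\wt X\longrightarrow\Grass(W)_\Cp,
\]
equivariant for the diagonal action of $\Pi$ on $W\otimes\Cp$. The preimages of connected affinoids in the finite covers of $X$ form a basis of the topology of $\wt X$. Replacing $X$ by such affinoids, we may therefore assume that $h$ maps $\wt X$ into one standard affine chart of the Grassmannian.

We show that $h$ is constant. Let $\eta$ be a Shilov point of $X$, and take $\Delta\to X$ from Lemma~\ref{LemShilov}. On an open torus $\BT\subset\Delta$ the bundles $F^i$ and $H$ are spanned by horizontal sections. By Corollary~\ref{CorShi}(b) the inclusion $H^+\subset W\otimes\BB^+_\dR$ on $\wt\BT$ is therefore defined over $B_\dR^+$. So $h$ maps all points above the image of $\BT$ into one $\Pi$-orbit $\mathfrak o\subset\Grass(W)(\Cp)$.

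Any two points of $\Delta$ lie in a common torus: take a closed polydisc containing both, and remove in each coordinate a residue class containing neither. Hence $\mathfrak o$ depends only on $\Delta$. The orbit $\mathfrak o$ is compact, so the image of $h^{-1}(\mathfrak o)$ in the Berkovich space of $X$ is closed. It contains the image of $\Delta$, and thus $\eta$. By equivariance $h$ maps every point above $\eta$ into $\mathfrak o$.

There are only finitely many Shilov points. So above the Shilov boundary each coordinate of $h$ takes its values in a compact subset of $\Cp$. By Lemma~\ref{LemCompact} the map $h$ is constant, with value $N_0\subset W\otimes\Cp$, say. The subspace $W\cap N_0$ is $\Pi$-stable and defines the required local system.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{PropFlat}]
Let $\CW_1\subset\CW$ be given by the lemma. It is de Rham by Theorem~\ref{ThmLZ}, and $\CW_{1,x}\supset\CW_x\cap H_x$. It has weight zero, because $\CW_{1,x}\otimes\Cp$ lies in the trivial semilinear representation $\CN_x$.

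Put $M_1=D_\dR(\CW_1)\subset M$, and apply the lemma again to $\CW_1$ and $H\cap M_1$. This gives a de Rham subsystem $\CU\subset\CW_1$ of weight zero. Since $\CW_{1,x}\subset M_{1,x}$, its fibers are
\[
\CU_x=\CW_{1,x}\cap\bigl((H\cap M_1)_x\otimes_\Kb\Cp\bigr)=\CW_{1,x}\cap H_x=\CW_x\cap H_x.
\]
Hence $D_\dR(\CU)_x=\CU_x\otimes\Kb\subset H_x$ for all $x$. So $D_\dR(\CU)\subset H$ and $\CU\subset H^+$.
\end{proof}

\section{Analytic Continuation}\label{SectCont}

\begin{proof}[Proof of Theorem~\ref{ThmMain}]
Part (a) is contained in Proposition~\ref{PropLocal}, whose notation we keep. We may make the finite extension of $K$ required there. This does not affect (b), and the subsystem in (c) will have canonically defined fibers, so it descends. Note that $\CE(\uD)$ has degree zero, because $\uD_{x_0}$ is weakly admissible.

\medskip\noindent
1. \emph{The bundle $H$.} Let $P=\CHom(M,D\otimes\CO_X)$ with its connection, and let $H_0\subset P$ be the subbundle of maps sending $F'$ into $F$. Define
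\[
H_{n+1}=\ker\bigl(\nabla:H_n\to(P/H_n)\otimes\Omega_X^1\bigr).
\]
These maps are $\CO_X$-linear, and by induction the $P/H_n$ are coherent and torsion free. As $X$ is smooth and connected, the chain becomes stationary as soon as its generic rank does. Its limit $H$ is the largest flat subbundle of $H_0$, and its formation commutes with restriction to open subspaces and with finite extension of $K$.

Let $Q$ be the $K$-algebra of all endomorphisms of $D\otimes_{K_0}K$ which preserve $F$ on $X$, or equivalently on $\BT$. Then $QH\subset H$. On $\BT$ the connection of $P$ is trivial, so $H|_\BT$ is spanned by its horizontal sections, and these form the space $Qj$. Hence $H$ has rank $\dim_KQ$.

The determinant, restricted to $H$, is a horizontal section of the flat bundle of homogeneous polynomial maps $H\to\CHom(\det M,\det D\otimes\CO_X)$ of degree $\dim D$. It is non-zero on $\BT$, so it vanishes nowhere. Therefore near every point $H$ has a section $\gamma$ which is an isomorphism. Comparing ranks we obtain
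\begin{equation}\label{EqGamma}
\gamma(F')=F\qquad\text{and}\qquad H=(Q\otimes_K\CO_X)\,\gamma .
\end{equation}

For $x\in X(\Kb)$ let $U_x$ be the space of morphisms $\CE(\CV)_x\to\CE(D)$ on $\CX_\Cp$ whose completion lies in $H_x$. Call $x$ \emph{good} if $U_x$ contains an isomorphism. This depends only on the underlying classical point. The isomorphism $\CV_{x_0}\otimes\CO_\CX\cong\CE(\uD)_{x_0}$ from Proposition~\ref{PropLocal} has completion $j_{x_0}$. So $x_0$ is good.

\medskip\noindent
2. \emph{Freezing the filtration.} Let $w\in X(K')$ with $K'/K$ finite. The filtration $F_w$ of $D\otimes K'$ is $Q$-stable. By \eqref{EqGamma} the filtration
\[
F^w:=\gamma^{-1}(F_w\otimes\CO)
\]
of $M$ is independent of $\gamma$, so it is defined on all of $X_{K'}$. Every section of $H$ maps $F^w$ into $F_w\otimes\CO$. Since $\nabla\gamma\in H\otimes\Omega^1_X$, the formula $\gamma(\nabla m)=d(\gamma m)-(\nabla\gamma)(m)$ shows that $F^w$ is flat.

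By a \emph{chart} we mean such a point $w$ together with a connected open subspace $Y\subset X_{K'}$ at all of whose points $\CE(\CV)[F^w]$ is trivial. We claim that the images of the charts cover $X$.

Given a point of $X$, let $C\supset\Cp$ be a completed algebraic closure of its residue field, and let $y\in X(C)$ be the resulting point. The value group of $C$ is countable. Choose $\gamma$ near $y$ and a lift $\iota$ of $y$ to $\BB^+_\dR(C)$. The completion of $\CE:=\CE(\CV)_y$ is $M_y^+$, and we identify it with $D\otimes\BB_\dR^+(C)$ by $\iota^*\gamma$. This takes $\Lambda(F')_y$ to $\Lambda(F)_y$, and it takes $\Lambda(F^w)_y$ to $\Lambda(F)_w$. In the notation of Proposition~\ref{PropClassical} we thus have
\[
\CE[F]_y=\CV_y\otimes\CO_\CX\qquad\text{and}\qquad\CE[F]_w=\CE(\CV)[F^w]_y\quad\text{for }w\in X(\Kb).
\]
The first bundle is trivial, so by that proposition the second is trivial for some $w$. The claim now follows from the openness in Theorem~\ref{ThmKL}.

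\medskip\noindent
3. \emph{Continuation across a chart.} Let $(w,Y)$ be a chart which contains a good point. By Theorem~\ref{ThmKL} we have $\CE(\CV)[F^w]=\CV^w\otimes\CO_\CX$ for a local system $\CV^w$ on $Y$. Completing along $\infty$ shows that $\CV^w$ is de Rham with $D_\dR(\CV^w)=(M,\nabla,F^w)$.

An isomorphism in $U_x$ at the good point $x$ identifies $\CE(\CV)[F^w]_x$ with $\CE(D)[F_w]$. So $\uD_w$ is weakly admissible. View $V_w=V_\cris(\uD_w)$ as a local system on $Y$ by pullback from $\Spa K'$, and put
\[
\CW=\CHom(\CV^w,V_w).
\]
Then $D_\dR(\CW)$ is $P$ with the filtration induced by $F^w$ and $F_w$. This filtration is flat, and its step of index zero contains $H$. Moreover $\CW_x\cap H_x=U_x$ for all classical points $x$ of $Y$. Indeed, both spaces consist of the maps from $\CE(\CV)_x$ to $\CE(D)$, with a pole allowed at $\infty$, whose completion lies in $H_x$. Proposition~\ref{PropFlat} therefore gives a local system $\CU_Y\subset\CW\cap H^+$ of weight zero with fibers $U_x$.

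Since $H\subset H_0$, the sections of $H^+$ map $\Lambda(F')$ into $\Lambda(F)$. So every local section $\alpha$ of $\CU_Y$ is also a morphism
\begin{equation}\label{EqAlpha}
\alpha:\ \CV\otimes\CO_\CX=\CE(\CV)[F']\longrightarrow\CE(D)[F]=\CE(\uD).
\end{equation}
At the good point the fiber of $\CU_Y$ contains an isomorphism $\CV^w_x\to V_w$. As $Y$ is connected, the same holds at every geometric point of $Y$. For such an element the map \eqref{EqAlpha} is an isomorphism away from $\infty$ between bundles of degree zero, hence an isomorphism. So $\uD$ is admissible on $Y$. At a classical point $x$ such an element lies in $H_x$ and is invertible over $B_\dR$, hence over $\Kb$. So all classical points of $Y$ are good.

\medskip\noindent
4. \emph{Conclusion.} The images of the charts form an open covering of $X$. In each of them either all classical points are good or none is, and every non-empty open set contains a classical point. Since $X$ is connected and $x_0$ is good, all classical points are good. By step 3 the family $\uD$ is admissible, which proves (b).

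By \eqref{EqAlpha} each $\CU_Y$ is a local subsystem of $\CHom(\CV,\CV(\uD))|_Y$. Its classical fibers $U_x$ do not depend on the chart, so the $\CU_Y$ descend and glue to a local subsystem $\CU$ on $X$. It is stable under $\End(\uD)$, and it has finite monodromy at classical points because it has weight zero.

An element of $U_{x_0}j_{x_0}^{-1}$ lies both in $(\End D\otimes B_\cris)^{\varphi=1}$ and in $Q\otimes_K\Kb$. It is thus fixed by an open subgroup of $\Gal(\Kb/K)$, so it is an endomorphism of the isocrystal $D$, and it preserves $F$. This gives $U_{x_0}=\End(\uD)\,j_{x_0}$. As $X$ is connected, every fiber of $\CU$ is free of rank one over $\End(\uD)$ and generated by an isomorphism. At a classical point such a generator is a potential isomorphism. This proves (c).
\end{proof}

\section{When does the local system exist?}\label{SectWhen}

\begin{proof}[Proof of Theorem~\ref{ThmCrit}]
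Clearly (a) implies (b). To see that (b) implies (c), apply Theorem~\ref{ThmMain} to $\pi^*\CV$ on each connected component of $X'$, viewed over its field of constants.

Assume (c). Every $V'\in\Rep_\Qp G$ is a direct summand of a sum of tensor products of copies of $V$ and its dual. So $\uD_{f\pi}(V')$ is transversal and admissible. The subsheaves $\CV(\uD_{f\pi}(V'))\subset V'\otimes_\Qp\BB_\dR$ form a tensor functor on $X'$ with the required fibers.

It remains to descend them. Let $Z$ be a resolution of the reduced space underlying $X'\times_XX'$; see \cite{Te}. Both pullbacks of our subsheaf to $Z$ are the subsheaf attached to the pullback of $\uD_f(V')$, so they agree. The morphisms $X'\to X$ and $Z\to X'\times_XX'$ are proper and surjective, hence covers in the v-topology. Local systems satisfy v-descent, by Theorem~\ref{ThmKL} and \cite[II.2.1]{FS}. So the subsheaves descend to $X$, and (a) follows.
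\end{proof}

\begin{proof}[Proof of Theorem~\ref{ThmRZ}]
The tangent space of $\CF$ at a point is $\Fg/F^0\Fg$. As $V$ is faithful, $F^i\Fg=\Fg\cap F^i\End V$. So for smooth $X$ the family $\uD_f(V)$ is transversal if and only if $df$ takes values in $F^{-1}\Fg/F^0\Fg$. This is the whole tangent space if and only if $\mu$ is minuscule.

\smallskip\noindent
(a) Suppose that the set in question is dense in a non-empty open subset of $X(L)$. Enlarge $K$ inside $L$ so that this subset has a $K$-rational point. The connected component of $X$ through that point is geometrically connected, and on it $\uD_f(V)$ is transversal by Theorem~\ref{ThmMain}(a). Since $f$ is \'etale, $\mu$ is minuscule, a contradiction.

\smallskip\noindent
(b) By Theorem~\ref{ThmKL} the locus $\CF^a$ is an open subspace in the sense of Berkovich, and it is clearly $J(\Qp)$-stable. It lies in $\CF^{wa}$ and has the same classical points \cite[Proposition 3.2]{CFS}, so it is dense in $\CF^{wa}$. It is connected by \cite[Theorems 1.1 and 3.2]{GL}, and connected Berkovich spaces are arcwise connected. By Theorem~\ref{ThmCrit} the inclusion of an open subspace of $\CF$ is interpolable exactly when the subspace lies in $\CF^a$. The last assertion is Theorem~\ref{ThmMain}(b).
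\end{proof}

Finally we determine how much of the conjecture survives for general $\mu$. Let $\Fg\otimes\Kb=\bigoplus_i\Fg_i$ be the grading defined by $\mu$. Let $a(\mu)$ be the largest dimension of a subspace $\mathfrak a\subset\Fg_{-1}$ with $[\mathfrak a,\mathfrak a]=0$. The infinitesimal argument below is the classical one for variations of Hodge structure; see \cite{CKT}.

\begin{corollary}\label{CorDim}
If $X$ is smooth and $f:X\to\CF$ is interpolable, then $df$ has rank at most $a(\mu)$. Conversely, every classical point of $\CF^{wa}$ lies on an embedded polydisc of dimension $a(\mu)$, defined over a finite extension of $\breve E$, whose inclusion is interpolable.
\end{corollary}

\begin{proof}
Let $x$ be a classical point of $X$, and choose $\mu$ so that it splits the filtration $f(x)$. Near $x$ write $f=\exp(u)f(x)$, where $u$ has values in $\bigoplus_{i<0}\Fg_i$. Transversality says that $\omega=\exp(-u)\,d\exp(u)$ has values in $\Fg_{-1}$, and it holds by Theorem~\ref{ThmCrit}. The part of degree $-2$ of the equation $d\omega+\frac12[\omega,\omega]=0$ gives $[\omega,\omega]=0$. So the image of $df$ at $x$ is an abelian subspace of $\Fg_{-1}$.

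Conversely let $z\in\CF^{wa}(\Kb)$ be split by $\mu$, and let $\mathfrak a\subset\Fg_{-1}$ be abelian. For the embedding $\mathfrak a\to\CF$, $u\mapsto\exp(u)z$, we have $\omega=du$, so its family is transversal. It is admissible at $0$, hence on a polydisc around $0$ by Theorem~\ref{ThmKL}. Now apply Theorem~\ref{ThmCrit}.
\end{proof}

\begin{example}
Let $G=\GL_n$. If no two weights of $\mu$ differ by exactly $1$, then $a(\mu)=0$, and every interpolable morphism from a smooth geometrically connected space is constant. For instance, take $n=2$, $b=p\cdot{\rm Id}$ and weights $(2,0)$. Then $\CF^{wa}$ is Drinfeld's upper half plane, and no disc in it carries a local system with fibers $V_\cris(\uD_x)$.
\end{example}

\appendix
\section{Three Lemmas on Analytic Functions}\label{App}

\begin{lemma}\label{LemEval}
Let $\BT$ be a torus over $K$, let $K'\subset\Kb$ be finite over $K$, and let $E\subset\CO(\BT_{K'})^m$ be a finite dimensional $\Qp$-subspace. The set of $x\in\BT(\Kb)$ for which the evaluation map $e_x:E\to\Kb^m$ is injective is open, and it meets $\BT(K)$.
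\end{lemma}

\begin{proof}
Fix a norm on $E$. The map $x\mapsto e_x$ is continuous for the operator norm, so the set is open. Choose $x\in\BT(K)$ such that the $\Qp$-rank of $e_x$ is maximal, and write $E=E'\oplus\ker e_x$. There is a $c>0$ with $|e_{x'}(g')|\ge c\,\|g'\|$ for all $g'\in E'$ and all $x'\in\BT(K)$ near $x$. By maximality $e_{x'}(E)=e_{x'}(E')$ for these $x'$.

Suppose $0\ne g\in\ker e_x$. Let $q$ be the lowest non-zero homogeneous term of the Taylor series of $g$ at $x$. It has some degree $s\ge1$. For $v\in K^d$ and large $n$ put $x_n=x+p^nv$, and write
\[
p^{-ns}g(x_n)=g'_n(x_n)\qquad\text{with}\quad g'_n\in E'.
\]
The left side tends to $q(v)$. So the $g'_n$ are bounded and have a convergent subsequence, which shows $q(v)\in e_x(E')$.

Choose $v$ with $q(v)\ne0$. Then the finite dimensional $\Qp$-vector space $e_x(E')$ contains $q(av)=a^sq(v)$ for all $a\in K$. The $s$-th powers span $K$ over $\Qp$, and $[K:\Qp]=\infty$. This is a contradiction.
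\end{proof}

\begin{lemma}\label{LemMonomial}
Let $C\supset\Cp$ be complete and algebraically closed, and let $r_1,\dots,r_d\in(0,1)$ be multiplicatively independent modulo $|C^\times|$. Let $\zeta$ be the point of the closed unit polydisc over $C$ given by $|\sum a_nT^n|=\max|a_n|r^n$. Let $C'$ be a completed algebraic closure of $\CH(\zeta)$.
\begin{enumerate}
\item Every neighborhood of $\zeta$ contains a point with coordinates in $\Kb$.
\item The invariants of the Galois group of $\CH(\zeta)$ in $\BB_\dR(C')$ are $\BB_\dR(C)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) A non-zero function has a unique dominant monomial at $\zeta$, and this monomial stays dominant when the radii move slightly. Monomials with different exponents have different absolute values at $\zeta$. So a rational subset containing $\zeta$ contains all points with every $|T_i|$ close to $r_i$. Some of these have coordinates in $\Kb$.

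\smallskip\noindent
(b) The field $L=\CH(\zeta)$ consists of the series $\sum_{n\in\BZ^d}a_nT^n$ with $|a_n|r^n\to0$. Allowing exponents in $\BZ[\frac1p]^d$ gives a perfectoid field $L_\infty$, the completion of a $\BZ_p^d$-extension of $L$. Let $\epsilon$ be the system of roots of unity with $t=\log[\epsilon]$. Let $\sigma_i$ be the automorphism which multiplies $T_i^\flat$ by $\epsilon$ and fixes the other $T_j^\flat$.

Let $x\in\BB^+_\dR(C')$ be invariant. Since $t$ is invariant, it suffices to show $\theta(x)\in C$; we can then subtract a lift, divide by $t$ and iterate. The same iteration and the Ax--Sen--Tate theorem show that $x\in\BB_\dR^+(L_\infty)$ and that $\theta(x)=\sum_{n\in\BZ^d}a_nT^n$ lies in $L$. We may assume $|\theta(x)|\le1$. Choose $a_n^\flat\in C^\flat$ with $\theta([a_n^\flat])=a_n$, and write
\[
x=\sum_{n\in\BZ^d}\bigl[a_n^\flat(T^\flat)^n\bigr]+tc\qquad\text{with}\quad c\in\BB^+_\dR(L_\infty).
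\]
Apply $\sigma_i-1$, divide by $t$, and apply $\theta$. This gives $\sum_{n\in\BZ^d}n_ia_nT^n=(1-\sigma_i)\theta(c)$. The right side contains no monomial with exponent in $\BZ^d$. So $n_ia_n=0$ for all $i$ and $n$, and $\theta(x)=a_0\in C$.
\end{proof}

\begin{lemma}\label{LemCompact}
Let $X$ be a smooth connected affinoid over $K$ and let $g\in\hO(\wt X)$. Assume that the values of $g$ at the points above the Shilov boundary of $X$ lie in a compact subset $S$ of $\Cp$. Then $g\in\Cp$.
\end{lemma}

\begin{proof}
The Shilov boundary of a finite \'etale cover of $X$ lies above that of $X$. So the supremum norm on $\hO(\wt X)$ can be computed above the Shilov boundary, and $\|q(g)\|\le\sup_S|q|$ for every polynomial $q$ over $\Cp$.

By Kaplansky's theorem \cite{Ka} the polynomials are dense in the algebra $C^0(S,\Cp)$ of continuous functions. Hence $q\mapsto q(g)$ induces a continuous homomorphism $C^0(S,\Cp)\to\hO(\wt X)$. As $\wt X$ is connected, it sends every idempotent to $0$ or $1$. The idempotents span a dense subspace, so the image is $\Cp$. The image contains $g$.
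\end{proof}

\end{document}
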